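# The Brauer Group of a Batyrev–Borisov Threefold and the Fundamental Group of its Mirror

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hodge numbers of a Calabi–Yau threefold leave two finite groups in its integral cohomology undetermined: the abelianized fundamental group and the Brauer group. Batyrev and Kreuzer predicted that mirror symmetry exchanges them, and checked this by computer for toric hypersurfaces. We calculate both groups for the complete intersection threefolds defined by nef-partitions, in every codimension, and prove the prediction for all Batyrev–Borisov mirror pairs of Calabi–Yau threefolds.

*Key words:* Brauer group, nef-partition, mirror symmetry, nearby cycles.

## §0. Introduction

Let $X$ be a smooth, connected, complex projective threefold with trivial canonical bundle and $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. By Poincaré duality, the torsion in $H^*(X;\mathbb Z)$ is determined by the two groups
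$$\operatorname{Tors}H^2(X;\mathbb Z)\cong\operatorname{Hom}(\pi_1X,\mathbb Q/\mathbb Z),\qquad \operatorname{Tors}H^3(X;\mathbb Z)\cong\operatorname{Br}(X).$$

What happens to these groups when $X$ is replaced by a mirror $X^\vee$?

Batyrev and Kreuzer [**BK**] proposed that
$$\operatorname{Br}(X)\cong\operatorname{Hom}(\pi_1X^\vee,\mathbb Q/\mathbb Z).\tag{$*$}$$
They verified $(*)$ for toric hypersurfaces by running through the 473,800,776 reflexive polytopes of dimension four, and they asked for a general explanation. The topology of toric complete intersection threefolds was studied by Doran and Morgan [**DM**]. However, as Braun, Kreuzer, Ovrut, and Scheidegger point out in [**BKOS**], a combinatorial formula for the torsion was known only for hypersurfaces.

Nor is $(*)$ a formal consequence of mirror symmetry. Addington [**A**] showed that the Brauer group of a Calabi–Yau threefold is not a derived invariant, and in general one expects only the weaker statement about $K$-theory discussed by Treumann [**T**].

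In Theorem 5.1, we calculate both torsion groups for the Calabi–Yau threefolds of the Batyrev–Borisov construction. They are the $\mathbb Q/\mathbb Z$-valued flat sections of two dual local systems on a finite graph. Passing to the mirror interchanges these local systems, and so $(*)$ follows (Corollary 6.1). No classification is used, even for hypersurfaces.

The local systems come from the integral affine structures of Haase and Zharkov [**HZ**] and Gross [**G2**]. The idea of comparing torsion through dual torus fibrations, and of obtaining classes from sections of a fibration, is due to Gross [**G1**]. In that picture, there may be additional Brauer classes which vanish on the torus fibres, and most of our work goes into excluding them.

We bound the Brauer group from both sides. In Sections 2 and 3, we show that a class which vanishes on the tori comes from rational surfaces defined by subsystems of the equations. It is then trivial, because the resulting genus one fibrations have no multiple fibres. In Section 4, we use nearby cycles to construct a non-zero torsion class from each non-zero flat section.

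## §1. Nef-Partitions and the Graph of Frames

Let $M$ and $N$ be dual lattices of rank $r+3$, let $T:=N\otimes\mathbb C^*$, and let $T_c$ be its compact subtorus. Put $[r]:=\{1,\dots,r\}$. If $Q\subset M_{\mathbb R}$ is a polytope and $n\in N$, then $Q^n$ is the face on which $n$ is minimal. Throughout, $A$ is an abelian group.

**Definition 1.1.** A *nef-partition* is a family of lattice polytopes $\Delta_1,\dots,\Delta_r\subset M_{\mathbb R}$, each containing $0$ and different from $\{0\}$, whose sum $\Delta$ is reflexive with interior point $0$. We write $\Delta_I:=\sum_{j\in I}\Delta_j$. The nef-partition is *irreducible* if $0$ is not in the relative interior of $\Delta_I$ for any $\emptyset\ne I\ne[r]$. Its *dual* is given by
$$\nabla_j:=\{n\in N_{\mathbb R}\mid \langle m,n\rangle\ge-\delta_{ij}\text{ for all }i\text{ and all }m\in\Delta_i\}.$$

By Borisov [**Bo**], the $\nabla_j$ form a nef-partition, with sum $\nabla$, whose dual is the original one. The polar polytopes are $\Delta^\circ=\operatorname{conv}\bigcup\nabla_j$ and $\nabla^\circ=\operatorname{conv}\bigcup\Delta_j$.

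Fix triangulations $\mathcal S$ of $\partial\Delta^\circ$ and $\mathcal T$ of $\partial\nabla^\circ$ which use all lattice points and whose fans are projective. Each vertex $a$ of $\mathcal S$ lies in exactly one $\nabla_i$. We call $i$ the *colour* of $a$; we have $\min_{\Delta_j}a=-\delta_{ij}$. The vertices $b$ of $\mathcal T$ are coloured in the same way.

The functions $\min_{\Delta_j}$ are linear on the cones over $\mathcal S$. Hence,
$$\{n\mid n\ge0\text{ on }\Delta_I\}\text{ is the union of the cones over }\mathcal S\text{ with no vertex of colour in }I.\tag{1}$$
Thus, the cones generated by $\Delta_I$ and $\nabla_{[r]-I}$ are dual, and irreducibility is preserved by duality.

Let $P$ be the toric variety of the fan over $\mathcal S$, and let $L_j$ be the globally generated line bundle with polytope $\Delta_j$. Let $X\subset P$ be the zero set of sections of $L_1,\dots,L_r$ which is transverse to all orbits. It is a smooth threefold with trivial canonical bundle, and its diffeomorphism type does not depend on the sections. The *mirror* $X^\vee$ is defined in the same way from $\mathcal T$ and the $\nabla_j$.

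We recall the following from [**BB1**]. If $L$ is globally generated on a complete toric variety, with polytope $Q$, then
$$H^k(L^{-1})=0\quad\text{for }k\ne\dim Q,\tag{2}$$
and the dimension of the remaining group is the number of lattice points in the relative interior of $Q$.

A lattice point in the relative interior of $\Delta_I$ is non-negative on every vertex of $\mathcal S$, and so is $0$. Hence, in the irreducible case, the Koszul complex shows that $X$ is connected and that $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. By the decomposition theorem of [**BB1**], §5, these conditions fail in the reducible case. *From now on, the nef-partition is irreducible.*

**Definition 1.2.** For a simplex $\sigma$ of $\mathcal S$ or $\mathcal T$, let $\sigma_j$ be its set of vertices of colour $j$. The simplex is *full* if no $\sigma_j$ is empty, and is a *frame* if every $\sigma_j$ has exactly one element. We write frames as $\mathbf a=(a_j)$ in $\mathcal S$ and $\mathbf b=(b_j)$ in $\mathcal T$. Simplices $\sigma\in\mathcal S$ and $\tau\in\mathcal T$ are *incident* if $\langle b,a\rangle=-\delta_{ij}$ for all $b\in\tau_i$ and $a\in\sigma_j$.

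**Lemma 1.3.** *Let $\tau\in\mathcal T$.*

*a) There are $a_j\in\nabla_j\cap N$ such that $\langle b,a_j\rangle=-\delta_{ij}$ for all $b\in\tau_i$.*

*b) If $\tau$ is full, then there are frames incident to $\tau$, and every vertex incident to $\tau$ lies in one. Any two such frames are joined by a chain of frames incident to $\tau$ in which consecutive members span a simplex with $r+1$ vertices.*

*The same holds with $\mathcal S$ and $\mathcal T$ interchanged.*

*Proof.* A facet of $\nabla^\circ$ containing $\tau$ is dual to a vertex $\sum a_j$ of $\nabla$. For $b\in\tau_i$, the inequalities $\langle b,a_j\rangle\ge-\delta_{ij}$ add up to an equality. This proves a).

Suppose that $\tau$ is full. The vertices incident to $\tau$ are the lattice points of the face of $\Delta^\circ$ on which $\sum b_j=-1$ for all frames $\mathbf b\subset\tau$. By a), this face contains every colour. The functions $-b_j$ map it onto the standard simplex, sending colour $j$ to the $j$-th vertex. The fibre over the barycentre is a convex polytope, subdivided into cells indexed by the full simplices in the face. The vertices of this subdivision are the frames, and its $1$-skeleton is connected. Finally, every maximal simplex in the face is full. ∎

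If $\mathbf a$ and $\mathbf b$ are incident frames, then $N=\mathbb Z\mathbf a\oplus\mathbf b^\perp$ and $M=\mathbb Z\mathbf b\oplus\mathbf a^\perp$.

**Definition 1.4.** The *graph of frames* $\Gamma$ has the frames of $\mathcal S$ and of $\mathcal T$ as vertices, and an edge for each incident pair. The local systems $\Lambda$ and $\Lambda^\vee$ on $\Gamma$ have stalks
$$\Lambda_{\mathbf b}=\mathbf b^\perp\subset N,\quad\Lambda_{\mathbf a}=N/\mathbb Z\mathbf a,\qquad \Lambda^\vee_{\mathbf a}=\mathbf a^\perp\subset M,\quad\Lambda^\vee_{\mathbf b}=M/\mathbb Z\mathbf b,$$
identified along the edges by the projections. We put $\Lambda_A:=\Lambda\otimes A$, and similarly for $\Lambda^\vee$.

These are dual local systems of rank three. An orientation of $N$ and the ordering of the colours orient them, so that $\bigwedge^2\Lambda^\vee\cong\Lambda$. Passing to the dual nef-partition preserves $\Gamma$ and interchanges $\Lambda$ and $\Lambda^\vee$.

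**Lemma 1.5.** *Let $v\in H^0(\Gamma;\Lambda_A)$, let $\sigma\in\mathcal S$ be full, and let $\mathbf b,\mathbf b'$ be frames incident to $\sigma$. Then, for every frame $\mathbf a\subset\sigma$,*
$$v_{\mathbf b'}=v_{\mathbf b}+\sum_j\langle b'_j,v_{\mathbf b}\rangle\,a_j\quad\text{in }N\otimes A,$$
*and $\langle b'_j,v_{\mathbf b}\rangle=0$ whenever $|\sigma_j|\ge2$.*

*Proof.* Both sides are annihilated by $\mathbf b'$ and agree modulo $\mathbf a$, which gives the formula. Compare the formulas for two frames in $\sigma$ which differ only in colour $j$. We obtain $\langle b'_j,v_{\mathbf b}\rangle(a_j-a_j')=0$, and $a_j-a'_j$ is primitive because $\mathcal S$ uses all lattice points. ∎

## §2. Patchworking and Residues

Let $h:M\to\mathbb Z$ be linear on the cones over $\mathcal T$ and strictly convex. For small $t>0$, let
$$f_j:=-1+\sum_{0\ne b\in\Delta_j\cap M}t^{h(b)}x^b .$$
In this section and the next, $X$ is defined by the $f_j$; transversality is shown in the proof of 2.1. Let $f_j^n$ be the part of $f_j$ supported on $\Delta_j^n$.

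For $J\subset[r]$, let $M_J:=M\cap\operatorname{span}\Delta_J$. Let $N_J$ be its dual, and let $T_J$ be the corresponding quotient of $T$. For $n\in N$, put
$$Z_J^n:=\{f_j^n=0,\ j\in J\}\subset T_J,\qquad d^n(J):=\dim\Delta_J^n-|J|.$$
We omit $n$ when $n=0$, and we omit $J$ when $J=[r]$. Thus, $Z=X\cap T$. The functions $d^n$ are submodular:
$$d^n(I\cup J)+d^n(I\cap J)\le d^n(I)+d^n(J).$$

**Residues**

Pushing $Z_J^n$ to infinity in the direction $n$ gives a homotopy class of maps $Z^n_J\to Z_J$. The circle determined by $n$ acts on $Z_J^n$. Pulling back to $S^1\times Z_J^n$ and integrating over $S^1$, we obtain
$$\operatorname{res}_n:H^k(Z_J;A)\to H^{k-1}(Z_J^n;A).$$
This map depends only on the image $\bar n\in N_J$, vanishes if $\bar n=0$, and commutes with pull-back along $Z\to Z_J$. If $\bar n$ is primitive, it is the usual residue along the toric boundary divisor $Z_J^n/\mathbb C^*$, pulled back to a trivial $\mathbb C^*$-bundle.

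By the Gysin sequence, for $k\le2$, the image of $H^k(X;A)$ in $H^k(Z;A)$ consists of the classes with $\operatorname{res}_a=0$ for all vertices $a$ of $\mathcal S$. The kernel is zero for $k=1$. For $k=2$, it consists of the $A$-linear combinations of classes of boundary divisors.

**Tropical varieties**

Let $V_j^n\subset N_{\mathbb R}$ be the set of $y$ at which the minimum of $h(b)+\langle b,y\rangle$ over $b\in\Delta_j^n\cap M$ is attained at least twice. Let $V^n_J:=\bigcap_{j\in J}V_j^n$. We label a cell of $V_J^n$ by the family $\pi=(\pi_j)_{j\in J}$ of sets on which the minima are attained.

The points $(b,e_j)$, for $b\in\Delta_j\cap M$, generate the cone $\{(m,y)\mid y_j\ge-\min_{\nabla_j}m\}$ in $M_{\mathbb R}\times\mathbb R^r$. The function $h$ triangulates this cone. Each maximal cone is spanned by a maximal simplex of $\mathcal T$, lifted in this way, together with all of the $(0,e_j)$. Therefore, the labels are precisely the families $\pi_j\subset\Delta^n_j\cap M$ with $|\pi_j|\ge2$ whose non-zero elements form a simplex of $\mathcal T$.

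In particular, the $\pi_j$ are simplices with linearly independent directions. So $V_J^n$ is the product of a vector space and a polyhedral complex of dimension at most $d^n(J)$, and hence
$$\text{a cellular sheaf on }V_J^n\text{ has no cohomology above degree }d^n(J).\tag{3}$$

Let $Z_\pi\subset T_J$ be defined by the terms of the $f_j$ which belong to $\pi_j$, with $t=1$. The following is a form of Viro's patchworking; compare [**V**], [**Mi**], and [**RSTZ**].

**Proposition 2.1.** *For small $t>0$, all of the $Z_J^n$ are empty or smooth of codimension $|J|$, and there are spectral sequences*
$$E_2^{p,q}=H^p(V_J^n;\mathcal H^q)\ \Longrightarrow\ H^{p+q}(Z_J^n;A),$$
*where $\mathcal H^q$ is a cellular sheaf with stalks $H^q(Z_\pi;A)$. They are natural in $A$ and for the maps $Z^n\to Z_J^n$.*

*The edge maps $\beta\mapsto\beta|_\pi$ are compatible with pull-back from $T_J$. If $\pi$ labels a cell of $V_J$ and $\pi^n:=(\pi_j\cap\Delta_j^n)$ labels a cell of $V_J^n$, then $(\operatorname{res}_n\beta)|_{\pi^n}=\operatorname{res}_n(\beta|_\pi)$.*

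*Proof.* Let $\mathcal P_J$ be the toric variety of the polyhedron
$$\sum_{j\in J}\operatorname{conv}\{(b,s)\mid b\in\Delta_j\cap M,\ s\ge h(b)\}.$$
It is proper over the $t$-line. On an orbit over $t=0$, the $f_j$ restrict to polynomials supported on simplices with independent directions. Thus, near $t=0$, their zero set $\mathcal X_J$ is transverse to all orbits, and so are its fibres for small $t\ne0$. With the toric log structure, $\mathcal X_J$ is proper, exact, and log smooth over a disc.

By Nakayama and Ogus ([**NO**], Theorem 5.1), such a morphism induces a topological fibre bundle of Kato–Nakayama spaces. Over $t\in[0,\epsilon]$, this bundle is the preimage of $\mathcal X_J$ in the product of the non-negative part of $\mathcal P_J$ with the compact subtorus of $T_J$. Its fibre over $t>0$ is homotopy equivalent to $Z_J$.

The fibre over $0$ is covered by its parts $K_\pi$ over the orbit closures. Here $K_\pi$ is homotopy equivalent to $Z_\pi$, it is empty unless all $|\pi_j|\ge2$, and $K_\pi\cap K_{\pi'}=K_{\pi\cap\pi'}$. We take the spectral sequence of this closed cover.

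The part of the bundle over the closure of the horizontal orbit selected by $n$ is the same construction for the $f_j^n$. The circle of $n$ acts on it fibrewise and preserves the cover. The projection $\mathcal P_{[r]}\to\mathcal P_J$ respects all of this. As our identifications are made by restricting from total spaces to fibres, the compatibilities follow. ∎

We let $F^1H^k(Z_J^n;A)$ denote the group of classes $\beta$ such that $\beta|_\pi=0$ for all $\pi$. It is preserved by pull-backs and by residues.

Call a label $\pi$ *central* if $0\in\pi_j$ whenever $0\in\Delta_j^n$. Every label is contained in a smallest central label. Thus, the central labels form a homotopy cofinal subposet, and the cohomology of a cellular sheaf may be calculated on this subposet.

The central labels of $V_J$ are the $\hat\tau:=(\tau_j\cup\{0\})_{j\in J}$, where $\tau\in\mathcal T$ has colour set $J$. For such a $\tau$, choose $b_j\in\tau_j$, and choose $a_j$ as in 1.3.a. The equations of $Z_{\hat\tau}$ are
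$$x^{-b_j}=g_j:=\sum_{b\in\tau_j}x^{b-b_j}\qquad(j\in J).\tag{4}$$
The $g_j$ are functions on the quotient $T'$ of $T_J$ by the one-parameter groups $a_j$, $j\in J$. The characters $x^{-b_j}$ identify $T_J$ with $(\mathbb C^*)^J\times T'$.

**Lemma 2.2.** *a) $Z_{\hat\tau}$ is connected, and $H^1(Z_{\hat\tau};A)=\big(M_J/\langle b_j: |\tau_j|=1\rangle\big)\otimes A$.*

*b) For each vertex $a$ of $\mathcal S$, we have $F^1H^1(Z_J^a;A)=H^1(V^a_J;A)$.*

*Proof.* If $|\tau_j|\ge2$, then $g_j$ is irreducible, since its Newton polytope is a simplex with primitive edges. These $g_j$ define distinct hypersurfaces. By (4), $Z_{\hat\tau}$ is their complement in $T'$. This gives a).

Let $i$ be the colour of $a$. If $i\notin J$, the central labels of $V_J^a$ are central for $V_J$. If $i\in J$, the piece belonging to a central label is given by (4), with the $i$-th equation replaced by $g_i=0$. It is the product of $\mathbb C^*$ with a dense open subset of $\{g_i=0\}$. In both cases, $\mathcal H^0=A$ on the central labels, which gives b). ∎

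**Chambers**

We need a topological analogue of the Koszul complex. Fix $n$, and let $U_I:=N_{\mathbb R}-\bigcup_{j\in I}V_j^n$. For a locally closed set $U$, let $A_U$ be the constant sheaf on $U$, extended by zero. Consider
$$\mathbf C:=A\otimes\bigotimes_{j\in[r]}\big[\mathbb Z_{U_{\{j\}}}\to\mathbb Z\big],$$
whose terms are the $A_{U_I}[|I|]$. If $\mathcal D\subset2^{[r]}$ is closed under taking subsets, the terms with $I\in\mathcal D$ form a subcomplex $\mathbf C(\mathcal D)$. The complex $\mathbf C(2^J)$ resolves the constant sheaf on $V_J^n$.

For a vertex $b$ of $\mathcal T$ of colour $i$, let $\Pi_b$ be the relatively open facet of $V_i$ with label $\{0,b\}$.

**Lemma 2.3.** *a) The hypercohomology of $A_{U_I}[|I|]$ is concentrated in degree $d^n(I)$.*

*b) If $n=0$ and $\emptyset\ne I\ne[r]$, it is zero. Hence, $H^1(V_J;A)=H^2(V_J;A)=0$ for all $J$.*

*c) If $n=0$, and $b$ has colour $i\notin I$, then the hypercohomology of $A_{\Pi_b\cap U_I}[|I|]$ is concentrated in degree $d(I\cup\{i\})$.*

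*Proof.* Let $U$ be a relatively open convex polyhedron with lineality space $W$. Then $H^*(N_{\mathbb R};A_U)=H^*(\overline U,\partial U;A)$. This is $A$ in degree $\dim U/W$ if $U/W$ is bounded, and is zero otherwise. Applying this to the components of $U_I$ and of $\Pi_b\cap U_I$ gives a) and c).

For b), let $w_j\in\Delta_j$, for $j\in I$, be the minimizing exponents on a component of $U_I$. Suppose that some $w_j\ne0$. Apply 1.3.a to the simplex formed by the non-zero $w_k$. Then $a_j$ lies in the recession cone of the component, but not in its lineality space.

If all $w_j=0$, the recession cone is $\{y\mid y\ge0\text{ on }\Delta_I\}$, which is not a vector space by irreducibility. In both cases, the component is unbounded modulo its lineality space. The two remaining terms, $I=\emptyset$ and $I=[r]$, contribute in degrees $0$ and $3$. ∎

**Proposition 2.4.** *For $k=1,2$, there is a homomorphism*
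$$\rho_k:H^k(X;A)\to H^0\big(\Gamma;\textstyle\bigwedge^k\Lambda^\vee\otimes A\big),$$
*natural in $A$, such that $\rho_k(\alpha)=0$ implies $\alpha|_Z\in F^1H^k(Z;A)$. The map $\rho_1$ is an isomorphism.*

*Proof.* For a frame $\mathbf b$, the piece $Z_{\hat{\mathbf b}}$ is the subtorus $\mathbf b^\perp\otimes\mathbb C^*$. So $\alpha$ restricts to an element $\alpha_{\mathbf b}\in\bigwedge^k\Lambda^\vee_{\mathbf b}\otimes A$.

Let $\tau$ be full, and let $\mathbf a$ be a frame incident to it. By (4), $Z_{\hat\tau}$ is the complement of the divisors $\{g_j=0\}$ in $T'=\Lambda_{\mathbf a}\otimes\mathbb C^*$. The residue of $\alpha|_{\hat\tau}$ along $\{g_j=0\}$ is $\operatorname{res}_{a_j}(\alpha|_{\hat\tau})$, which is zero by 2.1. As $k\le2$, the class $\alpha|_{\hat\tau}$ extends over $T'$.

For each frame $\mathbf b\subset\tau$, the map $Z_{\hat{\mathbf b}}\to T'$ is an isomorphism. Thus, all of these $\alpha_{\mathbf b}$ correspond to the same element of $\bigwedge^k\Lambda^\vee_{\mathbf a}\otimes A$. By 1.3.b, this element $\alpha_{\mathbf a}$ does not depend on $\tau$. We obtain a flat section $\rho_k(\alpha)$, and it determines every $\alpha|_{\hat\tau}$.

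By 2.2.a and 2.3.b, we have $H^1(Z;A)=H^0(V;\mathcal H^1)$. Hence, $\rho_1$ is injective.

Conversely, let $w$ be a flat section of $\Lambda_A^\vee$. On $Z_{\hat\tau}$, take the class of $w_{\mathbf a}\in M\otimes A$, where $\mathbf a$ is any frame incident to $\tau$. By 2.2.a and the mirror of 1.5, this class is independent of $\mathbf a$. So these classes define some $\beta\in H^1(Z;A)$.

If $\pi\subset\hat\tau$ is a central label of $V^a$ with non-zero elements $\tau$, then $a$ is incident to $\tau$, and we may choose $\mathbf a$ to contain $a$. Then $(\operatorname{res}_a\beta)|_\pi=\langle w_{\mathbf a},a\rangle=0$. Thus, $\beta$ extends to $X$. ∎

Since $b_1(X^\vee)=0$, applying 2.4 to the mirror yields

**Corollary 2.5.** $H^0(\Gamma;\Lambda_{\mathbb Q})=0$.

## §3. Classes Which Come From Surfaces

In this section, we determine the kernel of $\rho_2$ for $A=\mathbb Q/\mathbb Z$.

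Let $\mathcal J$ be the set of maximal elements of $\{J\subset[r]\mid d(J)\le2\}$. If $J\in\mathcal J$ and $I\not\subset J$, then $d(I\cup J)\ge3$, and so $d(I\cap J)\le d(I)-1$. In particular,
$$\text{an intersection of two or more distinct members of }\mathcal J\text{ has }d\le1.\tag{5}$$

**Lemma 3.1.** *Every class in $F^1H^2(Z;\mathbb Q/\mathbb Z)$ is the reduction of a sum of pull-backs of classes $\beta_J\in F^1H^2(Z_J;\mathbb Q)$, where $J\in\mathcal J$ and $d(J)=2$.*

*Proof.* By 2.2.a, on the central labels of $V_J$ there is an exact sequence
$$0\to\bigoplus_bA_{\Pi_b}\to M_J\otimes A\to\mathcal H^1\to0,$$
where $b$ runs over the vertices of $\mathcal T$ with colour in $J$. Using 2.3.b, we obtain
$$F^1H^2(Z_J;A)\hookrightarrow H^1(V_J;\mathcal H^1)\cong\bigoplus_bH^2(V_J;A_{\Pi_b}),$$
naturally in $J$ and $A$.

Suppose that $d(J)\le2$. By (3), the first map is an isomorphism, and the group for $A=\mathbb Q$ surjects onto the group for $A=\mathbb Q/\mathbb Z$. These groups vanish if $d(J)<2$. It remains to show that, for $b$ of colour $i$, the restriction map
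$$\bigoplus_{i\in J\in\mathcal J}H^2(V_J;A_{\Pi_b})\to H^2(V;A_{\Pi_b})$$
is surjective.

Write $\mathbf C_b(\mathcal D):=\mathbb Z_{\Pi_b}\otimes\mathbf C(\mathcal D)$. For $i\in J$, the complex $\mathbf C_b(2^{J-\{i\}})$ calculates $H^*(V_J;A_{\Pi_b})$. Let $\mathcal D$ be the union of the $2^{J-\{i\}}$ with $i\in J\in\mathcal J$.

If $I\subset[r]-\{i\}$ is not in $\mathcal D$, then $d(I\cup\{i\})\ge3$. By 2.3.c, therefore, $\mathbb H^2(\mathbf C_b(\mathcal D))$ surjects onto $H^2(V;A_{\Pi_b})$.

Now use the Mayer–Vietoris resolution of $\mathbf C_b(\mathcal D)$ belonging to this union. By (3) and (5), the complexes of the intersections have no hypercohomology above degree $1$. Hence, $\mathbb H^2(\mathbf C_b(\mathcal D))$ is generated by the groups $H^2(V_J;A_{\Pi_b})$. ∎

The next lemma shows that residues which come from different surfaces cannot cancel.

**Lemma 3.2.** *Let $a$ be a vertex of $\mathcal S$ with $Z^a\ne\emptyset$. Let $J\in\mathcal J$, and suppose that $d^a(J)=1$ and that $d^a(I)\ge1$ for all $I\supset J$. Then $H^1(V_J^a;A)$ injects into the quotient of $H^1(V^a;A)$ by the images of the groups $H^1(V^a_{J'};A)$, for $J'\in\mathcal J-\{J\}$.*

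*Proof.* We use the complex $\mathbf C$ for $n=a$. As $Z^a\ne\emptyset$, we have $d^a\ge0$. By submodularity, there is a largest set $I_0$ with $d^a(I_0)=0$. Let
$$\mathcal D:=2^{I_0}\cup\bigcup_{J'\in\mathcal J-\{J\}}2^{J'}.$$
It suffices to show that both of the maps
$$\mathbb H^1\big(\mathbf C(2^J)\big)\to\mathbb H^1\big(\mathbf C(2^J)/\mathbf C(2^J\cap\mathcal D)\big)\to\mathbb H^1\big(\mathbf C/\mathbf C(\mathcal D)\big)$$
are injective.

The second is injective because, by 2.3.a, $\mathbf C/\mathbf C(2^J\cup\mathcal D)$ has no hypercohomology in degree $0$. For the first, we show that $\mathbb H^1(\mathbf C(2^J\cap\mathcal D))=0$.

Suppose that $I\in2^J\cap\mathcal D$ and $I\not\subset I_0$. Then $I$ is contained in some $K=J\cap J'$, and $1\le d^a(K)\le d(K)\le1$ by (5). Thus, the face $\Delta_K^a$ is all of $\Delta_K$, and $\Delta_j^a=\Delta_j$ for $j\in I$. By 2.3.b, the term belonging to $I$ has no hypercohomology.

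It follows that $\mathbb H^1(\mathbf C(2^J\cap\mathcal D))=H^1(V^a_{J\cap I_0};A)$. This is zero by (3), since
$$d^a(J\cap I_0)\le d^a(J)+d^a(I_0)-d^a(J\cup I_0)\le0.\qquad∎$$

For $J\in\mathcal J$ with $d(J)=2$, choose a smooth projective fan in $(N_J)_{\mathbb R}$ which refines the normal fan of $\Delta_J$. Let $S_J$ be the closure of $Z_J$ in its toric variety. This is a smooth surface, and $S_J-Z_J$ is a simple normal crossing divisor. Each boundary curve belongs to a primitive vector of $N_J$.

**Lemma 3.3.** *a) The map $X\dashrightarrow S_J$ is dominant, and $S_J$ is a rational surface.*

*b) Let $C$ be a boundary curve of $S_J$, with primitive vector $\nu$. If some prime divisor of $X$ dominates $C$, then there is a vertex $a$ of $\mathcal S$ with $\bar a=\nu$ such that $Z^a$ dominates $C$.*

*Proof.* By (1), $M_J^\perp$ is the lineality space of a convex union of cones of our fan, and so is itself a union of cones. It defines an open subset $P^\circ\cong T_J\times P'$ of $P$, where $P'$ is complete of dimension $r-|J|+1$. Thus, $X^\circ:=X\cap P^\circ$ is proper over $Z_J$.

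The fibres are cut out in $P'$ by sections of the $L_j$, $j\notin J$. For non-empty $I\subset[r]-J$, the polytope of $\bigotimes_{j\in I}L_j$ on $P'$ has dimension
$$|I|+d(I\cup J)-2\ge|I|+1.$$
By (2), the Koszul complex of each fibre has $\mathbb H^0=\mathbb C$. So all fibres are non-empty, and the general fibre is a smooth connected curve. It has genus one, since $K_X$ is trivial.

In particular, $S_J$ is irreducible and dominated by $X$. Hence, it has no non-zero holomorphic $1$-forms or $2$-forms.

The polytope $\Delta_J$ is defined by inequalities $\langle m,a\rangle\ge-1$ and $\langle m,a\rangle\ge0$. So each of its facets either contains $0$ or has lattice distance one from $0$. Let $S'$ be the closure of $Z_J$ in the toric variety of $\Delta_J$. By transversality, $S'$ has toric singularities.

By adjunction, $-K_{S'}$ is the effective divisor cut out by the facets which contain $0$. This divisor is not zero, for otherwise $p_g(S_J)=1$. Therefore, all plurigenera of $S_J$ vanish, and $S_J$ is rational by Castelnuovo's criterion. This proves a).

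For b), choose a smooth modification $\widetilde X\to X$, which is an isomorphism over $X^\circ$, such that $\widetilde X\to S_J$ is a morphism. Let $Y\subset\widetilde X$ be the preimage of a small general disc transverse to $C$. It is a smooth surface fibred in curves of genus one.

By adjunction, the holomorphic volume form of $X$ induces a holomorphic $2$-form $\eta$ on $Y$, with no zeros off the special fibre. Along a component of the special fibre, the order of $\eta$ is the discrepancy of the corresponding divisor of $\widetilde X$. This is zero precisely when that divisor is not exceptional. By hypothesis, this happens for at least one component.

The form $\eta$ descends to the relatively minimal model $Y_0$ of $Y$. There, by Zariski's lemma, its divisor is a rational multiple of the special fibre. If the multiple were positive, $\eta$ would vanish on every component of the special fibre of $Y$. So $\eta$ has no zeros on $Y_0$.

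By Kodaira's canonical bundle formula, the special fibre of $Y_0$ is not a multiple fibre. By Kodaira's classification, it therefore has a component of multiplicity one (see [**BHPV**], V.7 and V.12). The corresponding divisor of $\widetilde X$ is not exceptional, and so is a boundary divisor of $X$, belonging to some vertex $a$. Multiplicity one means that $\bar a=\nu$. ∎

**Proposition 3.4.** *If $\alpha\in H^2(X;\mathbb Q/\mathbb Z)$ and $\rho_2(\alpha)=0$, then $\alpha$ lifts to $H^2(X;\mathbb Q)$.*

*Proof.* By 2.4 and 3.1, $\alpha|_Z$ is the reduction of $\sum_J\beta_J$, with $\beta_J\in F^1H^2(Z_J;\mathbb Q)$.

Fix $J$. If $n$ is interior to a two-dimensional cone whose orbit meets $S_J$, then $d^n(J)=0$. In that case, $V_J^n$ is a disjoint union of cells, and $\beta_J$ restricts to zero on $Z_J^n$. So $\beta_J$ vanishes on the small $2$-tori around the nodes of the boundary of $S_J$. Consequently, its residue along each boundary curve $C$ extends to a class $\kappa_C\in H^1(C;\mathbb Q)$.

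We claim that $\kappa_C$ is integral if $C$ is dominated by a divisor of $X$. Choose $a$ as in 3.3.b. By 2.2.b, $\operatorname{res}_a\beta_{J'}$ lies in $H^1(V^a_{J'};\mathbb Q)$ for every $J'$. If $d^a(J)=0$, then $\operatorname{res}_a\beta_J=0$ by (3).

Otherwise, $d^a(J)=1$. For $I\supset J$, the non-constant map from $Z^a$ to the boundary of $S_J$ factors through the quotient of $Z_I^a$ by the subtorus orthogonal to the face $\Delta^a_I$. That quotient has dimension $d^a(I)$, and so $d^a(I)\ge1$.

Since $\operatorname{res}_a(\alpha|_Z)=0$, Lemma 2.2.b shows that $\sum_{J'}\operatorname{res}_a\beta_{J'}$ is zero in $H^1(V^a;\mathbb Q/\mathbb Z)$. By 3.2, $\operatorname{res}_a\beta_J$ is zero in $H^1(V_J^a;\mathbb Q/\mathbb Z)$. As $\bar a$ is primitive, the claim follows.

By 3.3.a, $H^3(S_J;\mathbb Z)=0$. The Gysin sequence therefore provides classes $\xi_C\in H^2(S_J-C;\mathbb Q)$ with residues $\kappa_C$, and we may take $\xi_C$ integral whenever $C$ is dominated by a divisor of $X$. The class $\beta_J-\sum_C\xi_C$ extends to $S_J$, so its pull-back has no residues on $X$.

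If $C$ is not dominated by a divisor of $X$, then every divisor which maps into $C$ maps to a point. So the pull-back of $\xi_C$ has no residues on $X$ either. The remaining $\xi_C$ reduce to zero modulo $\mathbb Z$.

Thus, $\alpha$ agrees on $Z$ with the reduction of a class in $H^2(X;\mathbb Q)$. The difference is a $\mathbb Q/\mathbb Z$-linear combination of divisor classes, and this also lifts. ∎

## §4. Nearby Cycles and Translates of the Positive Locus

Let $G:=H^0(\Gamma;\Lambda_{\mathbb Q/\mathbb Z})$. We shall make $G$ act on a space which has the homology of $X$, and then move a $3$-cycle. We regard $N\otimes\mathbb Q/\mathbb Z$ as the torsion subgroup of $T_c$.

Here we use the degeneration of [**G2**]. Choose general positive real numbers $c_b$, and let $X_t\subset P$ be defined by the sections
$$1-t\sum_{0\ne b\in\Delta_j\cap M}c_bx^b$$
of the $L_j$. For small $t\ne0$, $X_t$ is diffeomorphic to $X$. The fibre $X_0$ is the union of the orbits $O_\sigma$ for which $\sigma\in\mathcal S$ is full.

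Let $P_{\ge0}$ be the non-negative part of $P$. It is a manifold with corners, and $P$ is a quotient of $P_{\ge0}\times T_c$. Let $B:=X_0\cap P_{\ge0}$. Near the cell of $\sigma$, the space $B$ is the product of a Euclidean space with $\prod_j\partial(\mathbb R_{\ge0}^{\sigma_j})$. So $B$ is a closed topological $3$-manifold. It is oriented by an orientation of $P_{\ge0}$ and the ordering of the colours. Its closed $3$-cells $B_{\mathbf a}$ are indexed by the frames of $\mathcal S$.

For $b\in\Delta_j\cap M$, the function $\lambda_{j,b}(\xi):=\xi^b/\sum_{b'\in\Delta_j\cap M}\xi^{b'}$ is continuous on $P_{\ge0}$. On the cell of $\sigma$, it is non-zero precisely when $b$ lies in the face $\Delta_j^\sigma:=\bigcap_{a\in\sigma}\Delta_j^a$. For $\theta\in T_c$, put
$$\gamma_j(\xi,\theta):=\sum_{0\ne b\in\Delta_j\cap M}c_b\,\lambda_{j,b}(\xi)\,\theta^b .$$
If $a\in\sigma_i$ and $u\in S^1$, then, over the cell of $\sigma$, translating $\theta$ by $a\otimes u$ multiplies $\gamma_j$ by $u^{-\delta_{ij}}$.

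**Definition 4.1.** Let $E$ be the quotient of
$$\big\{(\xi,\theta,t)\in P_{\ge0}\times T_c\times[0,\epsilon]\ \big|\ \gamma_j\in\mathbb R_{\ge0}\text{ and }\lambda_{j,0}=t\gamma_j\text{ for all }j\big\}$$
in which, over the cell of $\sigma$, we take $\theta$ modulo the subtorus spanned by those $\sigma_j$ for which $\gamma_j(\xi,\theta)=0$.

The equivalence relation is closed and semialgebraic, so $E$ is compact and triangulable. For $t>0$, the fibre $E_t$ is $X_t$. The fibre $E_0$ maps onto $X_0$, and onto $B$.

**Lemma 4.2.** $H^*(E_0;\mathbb Z)\cong H^*(X;\mathbb Z)$.

*Proof.* We show that the derived direct image of $\mathbb Z_{E_0}$ on $X_0$ is the complex of nearby cycles of the family $X_t$. The lemma then follows by properness.

Let $x\in O_\sigma\subset X_0$, and let $K$ be the set of $j$ for which $\gamma_j$ vanishes over $x$. The chart of $\sigma$ is a finite quotient of $\mathbb C^\sigma\times O_\sigma$. Since the $c_b$ are general, Bertini's theorem on $O_\sigma$ provides local coordinates, compatible with the finite group, in which the family is
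$$\prod_{a\in\sigma_j}z_a=t\quad(j\notin K),\qquad\prod_{a\in\sigma_j}z_a=tw_j\quad(j\in K).$$
Here the $w_j$ are among the coordinates along $O_\sigma$.

In a polydisc, and for small $t>0$, the factors with $j\in K$ are equivariantly contractible. Hence, the arguments of the $z_a$, for $a\in\sigma_j$ and $j\notin K$, define a homotopy equivalence from the Milnor fibre at $x$ to a finite quotient of $\prod_{j\notin K}(S^1)^{|\sigma_j|-1}$.

This map extends continuously to the part of $E$ over a neighbourhood of $x$. It restricts to a homeomorphism on the fibre of $E_0$ over $x$. So the natural map from the cohomology of this fibre to the stalk of the nearby cycles is an isomorphism. ∎

Let $\mathbf a$ be a frame. Over $B_{\mathbf a}$, we can make every $\gamma_j$ real and non-negative by translating $\theta$ within the subtorus spanned by $\mathbf a$. This gives a quotient map
$$q_{\mathbf a}:B_{\mathbf a}\times(\Lambda_{\mathbf a}\otimes S^1)\to E_0|_{B_{\mathbf a}}.$$
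Over the cell of $\sigma$, it collapses the subtorus spanned by those $\sigma_j$ for which $|\sigma_j|\ge2$ and $\gamma_j=0$.

**Lemma 4.3.** *The group $G$ acts on $E_0$, over $B$, in such a way that $v\in G$ acts through $q_{\mathbf a}$ as translation by $v_{\mathbf a}$. The action on $H_*(E_0;\mathbb Q)$ is trivial.*

*Proof.* For full $\sigma$, let $H_\sigma\subset T_c$ be the annihilator of the lattice points in all of the faces $\Delta_j^\sigma$ with $|\sigma_j|\ge2$. Over the cell of $\sigma$, the group $H_\sigma$ preserves these $\gamma_j$. It therefore acts on the part $E_\sigma$ of $E_0$ over that cell: translate $\theta$, and then restore the conditions $\gamma_j\ge0$, for $|\sigma_j|=1$, by using the circles of these $\sigma_j$. For every frame $\mathbf a\subset\sigma$, this action corresponds under $q_{\mathbf a}$ to translation.

Let $\mathbf b$ be a frame incident to $\sigma$. By 1.3.b and 1.5, $v_{\mathbf b}$ lies in $H_\sigma$, and it represents $v_{\mathbf a}$ for every frame $\mathbf a\subset\sigma$. Hence, the translations descend along the maps $q_{\mathbf a}$ and agree on overlaps. They define a continuous action of $G$.

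We claim that $H_\sigma$ is connected. If $\sigma$ is a frame, there is nothing to prove. In general, a frame $\mathbf a\subset\sigma$ splits off the $b_j$. So we must show that the differences of lattice points within the relevant $\Delta_j^\sigma$ generate a saturated sublattice of $\sigma^\perp$.

If $|\sigma|=r+1$, there is one relevant face, of dimension at most two. The lattice points of such a polytope affinely generate the lattice of its span. If $|\sigma|\ge r+2$, then $\sigma^\perp$ has rank at most one, and the claim is again clear.

Thus, $v$ acts trivially on the Borel–Moore homology of each $E_\sigma$, and hence unipotently on $H_*(E_0;\mathbb Q)$. As $v$ has finite order, it acts trivially. ∎

**Proposition 4.4.** $|G|\le|\operatorname{Tors}H_3(X;\mathbb Z)|$.

*Proof.* The $c_b$ are positive, so $s(\xi):=(\xi,1)$ is a section of $E_0\to B$. By 4.3,
$$c(v):=v_*s_*[B]-s_*[B]$$
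is a torsion element of $H_3(E_0;\mathbb Z)$. By 4.2, it suffices to show that $c$ is injective.

At the vertex of $B$ belonging to a maximal simplex $\sigma$, each $\Delta_j^\sigma$ is a single point $b_j$. By 1.3.b, these points form a frame $\mathbf b(\sigma)$. Near this vertex, no $\gamma_j$ vanishes, and $E_0\to B$ is a fibre bundle with central fibre $\Lambda_{\mathbf b(\sigma)}\otimes S^1$. Over the interior of $B_{\mathbf a}$, the map $q_{\mathbf a}$ is a homeomorphism.

So $E_0$ is an oriented $3$-torus bundle over an open set $B'\subset B$ which contains the vertices and the open $3$-cells. Let $\Gamma'\subset B'$ be the graph obtained by joining the centre of each $3$-cell to its vertices. Over $\Gamma'$, the maps $q_{\mathbf a}$ identify $E_0$ with the flat bundle $\Lambda\otimes S^1$, pulled back by $\sigma\mapsto\mathbf b(\sigma)$. They identify $s$ with the zero section, and $v\circ s$ with the flat section $v$.

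Restrict $c(v)$ to the Borel–Moore homology of the oriented $6$-manifold $E_0|_{B'}$. Apply Poincaré duality, and then restrict to $E_0|_{\Gamma'}$. The result is the difference of the fibrewise Thom classes of the two sections. It lies in
$$H^1\big(\Gamma';\textstyle\bigwedge^2\Lambda^\vee\big)=H^1(\Gamma';\Lambda)\ \subset\ H^3(E_0|_{\Gamma'};\mathbb Z).$$

To calculate it, lift $v$ to $\Lambda_{\mathbb Q}$ at each vertex of $\Gamma'$, and use these lifts to deform the sections until they agree at the vertices. Along each edge, the sections then differ by a loop, whose class is the difference of the two lifts. So, up to sign, we obtain the image of $v$ under the Bockstein homomorphism
$$H^0(\Gamma';\Lambda_{\mathbb Q/\mathbb Z})\to H^1(\Gamma';\Lambda).$$
Since $\Gamma'$ contains every frame $\mathbf a$, it remains to show that $H^0(\Gamma';\Lambda_{\mathbb Q})=0$.

Let $\tilde v$ be a rational flat section on $\Gamma'$. Suppose that frames $\mathbf a,\mathbf a'$ span a simplex $\sigma$ and differ only in colour $j$. Transport from $\mathbf a$ to $\mathbf a'$ through a frame $\mathbf b$ incident to $\sigma$ is
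$$n\mapsto n+\langle b_j,n\rangle a_j,$$
which is an affine function of $b_j\in\Delta_j^\sigma$.

Each vertex of $\Delta_j^\sigma$ occurs in $\mathbf b(\sigma')$ for some maximal $\sigma'\supset\sigma$. For those $b_j$, transport takes $\tilde v_{\mathbf a}$ to $\tilde v_{\mathbf a'}$. Hence, it does so for every $b_j\in\Delta_j^\sigma$. By 1.3.b, $\tilde v$ extends to a flat section on $\Gamma$, and so is zero by 2.5. ∎

## §5. The Main Theorem

We now combine the two bounds.

**Theorem 5.1.** *Let $X$ be the Calabi–Yau threefold of an irreducible nef-partition, of any codimension. Let $\Gamma$, $\Lambda$, and $\Lambda^\vee$ be as in Definition 1.4. Then*
$$\operatorname{Hom}(\pi_1X,\mathbb Q/\mathbb Z)\ \cong\ H^0\big(\Gamma;\Lambda^\vee\otimes\mathbb Q/\mathbb Z\big)$$
*and*
$$\operatorname{Br}(X)\ \cong\ H^0\big(\Gamma;\Lambda\otimes\mathbb Q/\mathbb Z\big).$$

*Proof.* The first isomorphism is the map $\rho_1$ of 2.4.

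Since $H^2(\mathcal O_X)=0$, we have
$$\operatorname{Br}(X)\cong\operatorname{Tors}H^3(X;\mathbb Z)\cong H^2(X;\mathbb Q/\mathbb Z)\big/\operatorname{im}H^2(X;\mathbb Q).$$
Using $\bigwedge^2\Lambda^\vee\cong\Lambda$, we regard $\rho_2$ as a map from $H^2(X;\mathbb Q/\mathbb Z)$ to $G$. It kills the image of $H^2(X;\mathbb Q)$ by 2.5, and it has no larger kernel by 3.4. So it induces an injection $\operatorname{Br}(X)\hookrightarrow G$.

By 4.4 and Poincaré duality, $|G|\le|\operatorname{Tors}H^3(X;\mathbb Z)|$. Hence, this injection is an isomorphism. ∎

*Remark 5.2.* Each of the two groups is the subgroup of $(\mathbb Q/\mathbb Z)^3$ fixed by finitely many explicit elements of $SL_3(\mathbb Z)$, namely the monodromies around the cycles of $\Gamma$. Thus, each can be read off from a Smith normal form, and each is generated by at most three elements.

## §6. Applications to Mirror Symmetry

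Duality of nef-partitions preserves $\Gamma$ and interchanges $\Lambda$ and $\Lambda^\vee$. Theorem 5.1 therefore gives the prediction of Batyrev and Kreuzer.

**Corollary 6.1.** *For every Batyrev–Borisov mirror pair $(X,X^\vee)$ of Calabi–Yau threefolds,*
$$\operatorname{Br}(X)\cong\operatorname{Hom}(\pi_1X^\vee,\mathbb Q/\mathbb Z)\qquad\text{and}\qquad\operatorname{Br}(X^\vee)\cong\operatorname{Hom}(\pi_1X,\mathbb Q/\mathbb Z).$$

Batyrev and Borisov [**BB2**] proved that $h^{1,1}(X)=h^{2,1}(X^\vee)$. The torsion subgroups of $H^4$ and $H^5$ are dual to those of $H^3$ and $H^2$, respectively. So we obtain an integral form of their theorem.

**Corollary 6.2.** *There are isomorphisms of abelian groups*
$$H^{\mathrm{even}}(X;\mathbb Z)\cong H^{\mathrm{odd}}(X^\vee;\mathbb Z)\qquad\text{and}\qquad H^{\mathrm{odd}}(X;\mathbb Z)\cong H^{\mathrm{even}}(X^\vee;\mathbb Z).$$

Some Brauer classes can be seen directly from the equations of $X$.

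**Corollary 6.3.** *Let $M'\subset M$ be generated by the lattice points of $\Delta_1,\dots,\Delta_r$. Then $\operatorname{Hom}(M/M',\mathbb Q/\mathbb Z)$ embeds in $\operatorname{Br}(X)$.*

*Proof.* An element $v\in N\otimes\mathbb Q/\mathbb Z$ which annihilates $M'$ lies in $\Lambda_{\mathbf b}\otimes\mathbb Q/\mathbb Z$ for every frame $\mathbf b$. It therefore defines a flat section, which is non-zero if $v\ne0$. ∎
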